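# On commutators in Chevalley groups over the $p$-adic integers

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $G$ be a simply connected Chevalley group and $\mathcal O$ a complete discrete valuation ring with finite residue field $k$. We show that every element of $G(\mathcal O)$ is a commutator, provided that $G(k)$ is perfect and the Lie algebra of $G$ over $k$ is simple. Outside type $A$, this covers $G(\mathbb Z_p)$ for all $p\geq5$, whatever the rank. In type $E_8$ it covers all primes.

**Keywords:** Chevalley groups, Ore's conjecture, Steinberg's cross-section, Hecke algebras.

## 1. Introduction

Let $G$ be the simply connected Chevalley group scheme with irreducible root system $\Phi$. Let $\mathcal O$ be a complete discrete valuation ring with residue field $k=\mathbb F_q$ of characteristic $p$. By Ore's conjecture, proved by Ellers–Gordeev [EG1] and Liebeck–O'Brien–Shalev–Tiep [LOST], all elements of a non-abelian finite simple group are commutators. We study the same question for the compact group $G(\mathcal O)$.

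Shalev [Sh] conjectured that every element of $\mathrm{SL}_n(\mathbb Z_p)$ is a commutator (with $p>3$ if $n=2$). Avni–Gelander–Kassabov–Shalev [AGKS] proved this for matrices with non-scalar reduction when $q>n+1$, and for $\mathrm{PSL}_n$ when $n$ is a proper divisor of $q-1$; see also Roy–Singh [RS, §7]. For the other root systems, [AGKS, Theorem 2.3] gives products of three commutators when $p$ is large in terms of $G$, and Smolensky [Sm] bounds the commutator width by a small constant. We know of no result in these types which shows that one commutator always suffices.

There are two difficulties. A solution of $[x,y]=g$ over $k$ need not lift to $\mathcal O$ unless the commutator map is smooth there, and the character sums used for small fields in [LOST] and [LWZ] do not address smoothness. Moreover, when $g$ reduces to the identity, one cannot expect any smooth solution (see [AGKS, Corollary 3.3]).

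Our starting point is Geck's method [Ge, §4] for determining character values. He singles out a rational class inside a regular conjugacy class by means of Steinberg's cross-section, and he counts its intersection with a Bruhat cell in the Hecke algebra. We use the same two ingredients to solve equations. They show that suitable cosets of unipotent radicals contain a copy of the cross-section (Lemma 2.3). On such a copy, the characteristic polynomial can be prescribed through an isomorphism of varieties. Hence solutions exist over every finite field, and they lift.

The group $G(k)$ is perfect unless $(\Phi,q)$ is $(A_1,2)$, $(A_1,3)$, $(C_2,2)$ or $(G_2,2)$. The Lie algebra $\mathfrak g$ of $G$ over $k$ is simple precisely when

$$p\text{ does not divide the connection index of }\Phi,\quad\text{and}\quad(\Phi,p)\neq(F_4,2),(G_2,3).\tag{$*$}$$

**Theorem A.** *If $G(k)$ is perfect and $(*)$ holds, then every element of $G(\mathcal O)$ is a commutator.*

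**Theorem B.** *Let $R$ be a Henselian local ring with finite residue field $k$ of any characteristic. If $G(k)$ is perfect, then every element of $G(R)$ with non-central image in $G(k)$ is a commutator.*

Thus Theorem A applies to $G(\mathbb Z_p)$ for all odd $p$ in types $B,C,D,F_4,E_7$, for $p\neq3$ in type $E_6$, for $p\geq5$ in type $G_2$, and for all $p$ in type $E_8$. For instance, every element of $E_8(\widehat{\mathbb Z})$ is a commutator. Perfectness is clearly necessary, and $(*)$ cannot simply be dropped (Example 7.8). Taking $R=k$ in Theorem B, one recovers Ore's conjecture for the untwisted groups without machine computation.

The passage to a Levi subgroup through the Gauss decomposition is due to Ellers–Gordeev [EG1]. For $\mathrm{GL}_n$ over a field, results like Proposition 4.1 are due to Lev [Le] and Nielsen [Ni]. Section 5 refines the lifting argument of [AGKS, Proposition 3.1].

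We do not treat twisted groups, nor elements with central reduction when $(*)$ fails. In particular, we obtain Shalev's conjecture itself only for $p\nmid n$.

**Contents.** 2. Regular classes and Bruhat cells. 3. Levi subgroups and maximal tori. 4. Elements with non-central reduction. 5. Elements with central reduction. 6. The trivial central element. 7. Non-trivial central elements.

**1.1. Notation and conventions.** Let $\Delta=\{\alpha_1,\dots,\alpha_r\}$ be the simple roots, $X$ the weight lattice and $W$ the Weyl group. We use Bourbaki's labelling and coordinates $\varepsilon_i$, with $r\geq3$ in type $B$ and $r\geq4$ in type $D$. Let $B=TU$ be the standard Borel subgroup, $U^-$ the opposite of $U$, and $u_\gamma(t)$ the root elements. A bar denotes reduction to $k$, and $[x,y]=xyx^{-1}y^{-1}$. A semisimple element is *regular* if no root takes the value $1$ on it. Its centraliser is then a maximal torus, as $G$ is simply connected. For $g\in\mathrm{GL}_n$, let $\chi(g)\in\mathbb A^{n-1}$ be the list of coefficients of its characteristic polynomial, without the leading and constant ones. We always assume that $G(k)$ is perfect, hence quasisimple.

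## 2. Regular classes and Bruhat cells

In §2.1 and §2.2, $H$ is a split reductive group over $k$ with simply connected derived group, and $B,U,W$ refer to $H$.

**2.1. Steinberg's cross-section.** Let $w$ be a Coxeter element, that is, a product of all simple reflections, each taken once. Let $\dot w$ be any representative and $U_w:=U\cap\dot wU^-\dot w^{-1}$. The following hold over $\bar k$.

(a) The map $U\times U_w\dot w\to U\dot wU$, $(u,v)\mapsto uvu^{-1}$, is bijective [HL, Theorem 3.6].

(b) If $H=\mathrm{GL}_n$, then $\chi\colon U_w\dot w\to\mathbb A^{n-1}$ is an isomorphism [St1, Theorem 7.9].

(c) Each regular class meets $B\dot wB$ in exactly one $B$-orbit [Ge, Proposition 4.7].

The references concern simply connected semisimple groups; one reduces to that case by splitting off a central factor. By uniqueness, (a) also holds on $k$-points if $\dot w\in H(k)$.

**2.2. Counting in the Hecke algebra.** For $g\in H(k)$ and $\tau\in W$, put

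$$c_g(\tau):=|\{hB(k)\in H(k)/B(k)\mid h^{-1}gh\in B\dot\tau B\}|.$$

This is positive exactly when the $H(k)$-class of $g$ meets $B\dot\tau B$. It is the trace of $gT_\tau$ on the permutation module of $H(k)/B(k)$, where $T_\tau$ is the standard basis element of the Hecke algebra; compare [Ge, Remark 4.12]. So $T_\tau\mapsto c_g(\tau)$ is a trace function. For a simple reflection $s$, we obtain:

(a) $c_g(s\tau s)=c_g(\tau)$ if $\ell(s\tau s)=\ell(\tau)$.

(b) $c_g(\tau)=q\,c_g(s\tau s)+(q-1)c_g(s\tau)$ if $\ell(s\tau s)=\ell(\tau)-2$.

By [GP, Theorem 3.2.9], every $\tau$ can be brought to minimal length in its class by conjugations with simple reflections which never increase the length. Furthermore (see [GP, §8.2]):

(c) $c_g$ is constant on the elements of minimal length in a conjugacy class of $W$.

**Lemma 2.3.** *Let $N$ be the unipotent radical of a proper parabolic $k$-subgroup of $\mathrm{GL}_n$. Let $a\in\mathrm{GL}_n(k)$, and let $f\in k[t]$ be monic of degree $n$ with $f(0)\neq0$. Then there are $x\in\mathrm{GL}_n(k)$ with characteristic polynomial $f$ and a closed $k$-subgroup $N_0\subseteq N$ such that*

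$$N_0\to\mathbb A^{n-1},\qquad\nu\mapsto\chi(\nu ax),$$

*is an isomorphism.*

*Proof.* After shrinking $N$ and conjugating, we may assume that $N$ belongs to the standard maximal parabolic subgroup given by the $j$-th simple root. Put $w:=s_js_{j-1}\cdots s_1s_{j+1}\cdots s_{n-1}$. Every root of $U_w$ involves the $j$-th simple root, so $U_w\subseteq N$.

Let $g$ be the companion matrix of $f$. We claim that $c_g(\tau)>0$ whenever $\tau$ has full support, that is, involves every simple reflection. (For results of this kind, see also [EG2].) A permutation of full support and of minimal length in its class is a Coxeter element. In that case the claim follows from §2.2(c), since $g$ lies in a Coxeter cell. Conjugations as in §2.2(a) preserve the support. So otherwise we may assume that $\ell(s\tau s)=\ell(\tau)-2$ for some $s$. Then $s\tau$ is shorter and still has full support, and §2.2(b) completes the induction.

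A product $B\dot\tau B\dot sB$ contains the cell of the longer one of $\tau$ and $\tau s$. Hence $Ba^{-1}B\dot wB$ contains a cell of full support, and so it meets the class of $g$. Conjugating by $B(k)$, we find a conjugate $x$ of $g$ with $ax\in B\dot wB$. For a suitable representative $\dot w$, we have $ax\in U\dot wU$. By §2.1(a), $ax\in uU_w\dot wu^{-1}$ for some $u\in U(k)$.

Put $N_0:=uU_wu^{-1}$. This lies in $N$, because $N$ is normal in $U$. Now $N_0ax=uU_w\dot wu^{-1}$, and §2.1(b) applies. ∎

**Lemma 2.4.** *Every non-central $g\in G(k)$ is conjugate to an element of $B\dot w_IB$, where $\varnothing\neq I\subseteq\Delta$ and $w_I$ is a Coxeter element of $W_I$.*

*Proof.* Suppose first that $g$ fixes a chamber of the building $G(k)/B(k)$. It does not fix all chambers, so some fixed chamber is adjacent to a chamber that is moved. Then a conjugate of $g$ lies in $B\dot sB$ for a simple reflection $s$.

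Otherwise, conjugate $g$ into a standard parabolic subgroup $P_I$ with $I$ minimal; then $I\neq\varnothing$. The image $g_I$ of $g$ in the Levi factor $L_I$ lies in no proper parabolic $k$-subgroup of $L_I$. Let $C$ be the centraliser in $L_I$ of its semisimple part. This group is connected, and $g_I$ lies in a Borel $k$-subgroup of $C$. If $C$ were not a torus, a $k$-cocharacter defining that Borel subgroup would define a proper parabolic subgroup of $L_I$ containing $g_I$. So $C$ is a torus and $g_I$ is regular semisimple in $L_I$.

By §2.1(c), $C$ acts transitively on the non-empty variety of Borel subgroups of $L_I$ which are in position $w_I$ to their $g_I$-conjugate. By Lang's Theorem this variety has a $k$-point, which gives the assertion. ∎

## 3. Levi subgroups and maximal tori

**3.1. Maximal parabolic subgroups.** Fix $\alpha\in\Delta$, with fundamental weight $\varpi$, and put $J:=\Delta\setminus\{\alpha\}$. Let $P=LQ$ be the corresponding maximal parabolic subgroup and $Q^-$ the opposite of $Q$. The *$i$-th layer* is the $L$-module spanned by the root vectors whose roots have coefficient $i$ at $\alpha$. On the open cell $\Omega:=Q^-LQ$ we have the projection $\mathrm{pr}\colon\Omega\to L$.

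Assume that each connected component $K$ of $J$ has type $A_{n_K-1}$. Then $L=\bigl(\prod_K\mathrm{SL}_{n_K}\bigr)\rtimes\alpha^\vee(\mathbb G_m)$. Using $\varpi$ and the fundamental representation of $L$ at one end of each $K$, we identify

$$L=\Bigl\{((l_K)_K,t)\in\prod_K\mathrm{GL}_{n_K}\times\mathbb G_m\ \Big|\ \det l_K=t^{m_K}\text{ for all }K\Bigr\}$$

for certain integers $m_K$; here $t=\varpi(l)$. Put $\chi_L(l):=(\varpi(l),(\chi(l_K))_K)\in\mathbb G_m\times\mathbb A^{r-1}$.

Let $R$ be as in Theorem B, and let $x\in L(R)$ be such that $\bar x$ is regular semisimple in $G$.

(a) *If $x'\in L(R)$ and $\chi_L(x')=\chi_L(x)$, then $x'$ is conjugate to $x$ in $L(R)$.* Indeed, $x_K$ and $x'_K$ have the same characteristic polynomial, with separable reduction. So they are conjugate in $\mathrm{GL}_{n_K}(R)$. The norm map of the étale algebra $R[x_K]$ is surjective on units, so the conjugating matrix can be given determinant $1$.

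(b) *All elements of $xQ(R)$ and of $Q^-(R)x$ are conjugate to $x$.* Indeed, $1-\mathrm{Ad}(x)$ is invertible on the $i$-th layer for $i\neq0$, and one works down the central filtrations of $Q$ and $Q^-$.

For $w\in W$, let $T_w$ be a maximal $k$-torus of type $w$. The character group of $T_w(k)$ is $X/(qw-1)X$, and the Frobenius map has the same orbits on roots as $w$; see [Ca, §3.2, §3.3].

**Lemma 3.2.** (a) *If a root $\gamma$ is trivial on $T_w(k)$, then $w\gamma=\gamma$. Moreover, either $q=2$, or $q=3$ and $\gamma$ is a long root in type $A_1$ or $C_r$.*

(b) *Suppose that no root is trivial on $T_w(k)$, and that $\Phi$ lies in a $\mathbb Z[w]$-submodule of $X$ with $d$ generators. Then there are $d$ elements of $T_w(k)$ such that no root is trivial on all of them.*

*Proof.* (a) Write $\gamma=qw\mu-\mu$ with $\mu\in X$. Then

$$|\gamma|^2=(q-1)^2|\mu|^2+q\,|w\mu-\mu|^2.$$

If $w\mu\neq\mu$, then $w\mu-\mu$ is a non-zero vector of the root lattice, so it is at least as long as a short root. As $(\Phi,q)\neq(G_2,2)$, this makes $\gamma$ longer than a long root, which is absurd. Hence $w\mu=\mu$ and $\gamma=(q-1)\mu$. The only roots which are divisible in $X$ are the long roots in types $A_1$ and $C_r$, which are twice a primitive weight.

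(b) The $d$ generators define a homomorphism $T_w(k)\to(\bar k^\times)^d$ whose kernel is killed by all roots. Its image has $d$ generators, and we take preimages of these. ∎

**3.3. The choice of $\alpha$.** We take $\alpha$ as in the following table. For each component $K$ we list $(j,n_K)$, where $\alpha$ is joined to the $j$-th node from one end of $K$.

| Type | $A_r$ | $B_r,\ C_r$ | $D_r$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|---|---|---|
| $\alpha$ | $\alpha_1$ | $\alpha_r$ | $\alpha_r$ | $\alpha_3$ | $\alpha_2$ | $\alpha_2$ | $\alpha_3$ | $\alpha_1$ |
| $(j,n_K)$ | $(1,r)$ | $(1,r)$ | $(2,r)$ | $(1,2),(2,5)$ | $(3,7)$ | $(3,8)$ | $(1,3),(1,2)$ | $(1,2)$ |

In type $A_1$ there is no component. In type $D_4$ we allow all three end nodes, which are related by graph automorphisms. In type $C_2$ with $q\geq4$ we also allow $\alpha_1$.

We claim that *in each case, $L(k)$ contains a regular semisimple element of $G$.* Let $w=\prod_Kw_K$, where $w_K$ is the standard $n_K$-cycle, and choose $T_w\subseteq L$. The fixed space of $w$ is spanned by $\varpi$. It contains a root only in types $A_1$, $C_2$, $G_2$. By Lemma 3.2(a) and our restrictions on $q$, no root is trivial on $T_w(k)$ in any case.

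It remains to check that Lemma 3.2(b) applies with $d=1$. For $\alpha=\alpha_r$ in types $C_r$ and $D_r$, take the generator $\varepsilon_r$. In all other cases take $\alpha$. Its projection to the span of $K$ is minus the $j$-th fundamental weight of $K$. So $w_K\alpha-\alpha=\pm(e_{j+1}-e_1)$, in the usual coordinates $e_i$ for $K$. Since $\gcd(j,n_K)=1$, the translates of this root under $w_K$ span $\mathbb ZK$. The $n_K$ are pairwise coprime, so each $w_K$ is a power of $w$. Thus the $w$-orbit of $\alpha$ spans $\mathbb Z\Phi$.

## 4. Elements with non-central reduction

Let $\alpha$ be as in §3.3. We call $\sigma\in W$ *transverse* if $\sigma^{-1}\varpi\neq\varpi$ and no component $K$ of $J$ is orthogonal to $\sigma^{-1}\varpi$. For example, $s_\alpha$ is transverse, since $s_\alpha\varpi=\varpi-\alpha$.

**Proposition 4.1.** *Let $x\in L(R)$ be such that $\bar x$ is regular semisimple in $G$. Let $g\in G(R)$ satisfy $\bar g\in P\dot\sigma P$ with $\sigma$ transverse. Then $g$ is a product of a conjugate of $x$ and a conjugate of $x^{-1}$. In particular, $g$ is a commutator.*

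*Proof.* Suppose that we have found $h\in Q(R)$ and an $L(R)$-conjugate $x'$ of $x$ such that

$$hgh^{-1}\in\Omega(R)\qquad\text{and}\qquad\chi_L\bigl(\mathrm{pr}(hgh^{-1})\,x'\bigr)=\chi_L(x).\tag{a}$$

Write $hgh^{-1}=u^-lu=(u^-lx')(x'^{-1}u)$. By §3.1(a) and (b), the two factors are conjugate to $x$ and $x^{-1}$. So, by Hensel's Lemma, it suffices to solve (a) over $k$ at a point where the left hand side, as a function of $h$, has surjective differential.

We may assume that $\sigma$ is shortest in $\sigma W_J$. It then has a reduced expression $\sigma=s_{\beta_1}\cdots s_{\beta_m}s_\alpha$. For suitable representatives of the simple reflections, $u_{-\beta}(t)\in U\dot s_\beta\beta^\vee(t)U$ for all $t\neq0$. Hence

$$u_{-\beta_1}(1)\cdots u_{-\beta_m}(1)\,u_{-\alpha}(t)=u(t)\,\dot\sigma\,\alpha^\vee(t)\,u'(t)$$

with morphisms $u,u'\colon\mathbb G_m\to U$. Thus $u(t)\dot\sigma\in U^-\alpha^\vee(t)^{-1}U$. Write $u(t)\in(U\cap L)\,v(t)$ with $v(t)\in Q$. Then

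$$v(t)\dot\sigma\in\Omega\qquad\text{and}\qquad\varpi\bigl(\mathrm{pr}(v(t)\dot\sigma)\bigr)=t^{-1}.$$

Replacing $g$ by a conjugate, we assume that $\bar g=\dot\sigma b$ with $b\in P(k)$. Let $b_L$ be the Levi component of $b$.

Let $N\subseteq L$ be generated by the root subgroups of those roots $\beta$ of $L$ with $(\beta,\sigma^{-1}\varpi)>0$. Then $\dot\sigma N\dot\sigma^{-1}\subseteq Q$. By transversality, $N$ is a product of unipotent radicals of proper parabolic subgroups, one in each $\mathrm{SL}_{n_K}$. For $\nu\in N$ put $h(t,\nu):=v(t)\dot\sigma\nu\dot\sigma^{-1}\in Q$. Then

$$\mathrm{pr}\bigl(h(t,\nu)\,\bar g\,h(t,\nu)^{-1}\bigr)=\mathrm{pr}(v(t)\dot\sigma)\,\nu\,b_L.\tag{b}$$

The value of $\varpi$ on (b) is $t^{-1}t_0$, where $t_0:=\varpi(b_L)$.

Put $a:=\mathrm{pr}(v(t_0)\dot\sigma)$. For $t=t_0$, the element (b) equals $(a\nu a^{-1})ab_L$. We apply Lemma 2.3 in each factor of $L$, to the group $aNa^{-1}$, the element $ab_L$ and the characteristic polynomial of $\bar x_K$. By §3.1(a), we obtain an $L(k)$-conjugate $\bar x'$ of $\bar x$ and a subgroup $N_0\subseteq N$ such that $\nu\mapsto\chi_L(a\nu b_L\bar x')$ is an isomorphism from $N_0$ onto $\{\varpi(\bar x)\}\times\mathbb A^{r-1}$.

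Consequently, the morphism

$$\mathbb G_m\times N_0\to\mathbb G_m\times\mathbb A^{r-1},\qquad(t,\nu)\mapsto\chi_L\bigl(\mathrm{pr}(v(t)\dot\sigma)\,\nu\,b_L\,\bar x'\bigr),$$

takes the value $\chi_L(\bar x)$ at a $k$-point $(t_0,\nu_0)$. Its Jacobian matrix at this point is block triangular with invertible diagonal blocks. Finally, we lift $\bar x'$ to an $L(R)$-conjugate $x'$ of $x$. ∎

**Lemma 4.2.** *Let $g\in G(k)$ be non-central and $(\Phi,q)\neq(C_2,3)$. Then, for some $\alpha$ allowed in §3.3, a conjugate of $g$ lies in $P\dot\sigma P$ with $\sigma$ transverse.*

*Proof.* Take $I$ as in Lemma 2.4. If $\alpha\in I$, then $\sigma=s_\alpha$ will do. By §2.2(c), we may replace $I$ by any subset of $\Delta$ which is $W$-conjugate to it. This settles types $A_1$, $C_2$ and $D_4$.

It also settles type $E_6$. There, subsets of $\Delta$ with isomorphic diagrams are $W$-conjugate [GP, §2.3], and each non-empty diagram occurs for a subset containing $\alpha_3$. Indeed, if $\alpha_5\in I$ we use the symmetry of the diagram. If $I\subseteq\{\alpha_1,\alpha_2,\alpha_4,\alpha_6\}$, we use a subset of $\{\alpha_1,\alpha_2,\alpha_3,\alpha_5\}$.

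In the remaining types, suppose that $\alpha\notin I$. Then $g$ fixes a point of $G(k)/P(k)$, but not all points. Join $hP$ and $h'P$ if $h^{-1}h'\in P\dot s_\alpha P$. This graph is connected, so some fixed point is joined to a point that is moved. Hence a conjugate of $g$ lies in $P\dot s_\alpha P\dot s_\alpha P\setminus P$. It therefore lies in $P\dot\sigma P$, where $\sigma=s_\alpha$, or $\sigma=s_\alpha\tau s_\alpha\notin W_J$ with $\tau\in W_J$.

In the second case, put $\beta:=\tau^{-1}\alpha$. Then $\beta\neq\alpha$ and

$$\sigma^{-1}\varpi=\varpi-\beta-c\,\alpha,\qquad c:=1-\langle\beta,\alpha^\vee\rangle\in\{0,1,2\}.$$

The projections $\alpha_K,\beta_K$ to the span of a component $K$ have the same non-zero length. So $\sigma$ is transverse unless $\beta\perp\alpha$ and $\beta_K=-\alpha_K$ for some $K$.

The last equality forces $n_K=2j$, which leaves only types $A_2$, $G_2$, $F_4$. In types $A_2$ and $G_2$, no two roots of equal length are orthogonal. In type $F_4$ we have $K=\{\alpha_4\}$, and $\beta$ is one of $\alpha_3+\alpha_4$, $\alpha_2+\alpha_3+\alpha_4$, $\alpha_1+\alpha_2+\alpha_3+\alpha_4$. None of these is orthogonal to $\alpha_3$. ∎

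**4.3. The group $\mathrm{Sp}_4(3)$.** Here $P$ is the stabiliser of a Lagrangian plane in $V=k^4$. A conjugate of $g$ lies in $P\dot s_\alpha P$ if $\dim(\Lambda\cap g\Lambda)=1$ for some Lagrangian plane $\Lambda$. We show that such a plane exists when $g^2\neq\pm1$.

Suppose that $g$ has an eigenvector. Then either $\pm g$ is a single Jordan block, or $V=V_1\perp V_2$ with invariant planes such that $g$ has an eigenvector in $V_1$ and is non-scalar on $V_2$. In both cases there is an eigenvector $v$ such that $g$ is non-scalar on $v^\perp/\langle v\rangle$. Take for $\Lambda/\langle v\rangle$ a line in this quotient which $g$ moves.

Suppose that $g$ has no eigenvector. Its minimal polynomial is self-reciprocal and differs from $t^2+1$, so it has degree $4$. Thus $g$ has at most two invariant planes, and these contain at most $8$ projective points. The quadratic form $v\mapsto\langle v,gv\rangle$ is non-degenerate, because $g-g^{-1}$ is invertible. So it vanishes at $10$ or more projective points. Choose such a point $\langle v\rangle$ outside the invariant planes, and let $\Lambda$ be spanned by $v$ and $gv$.

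Now let $g^2=\pm1$ with $g$ non-central. There are two such classes, and both meet the extraspecial subgroup $E=2^{1+4}_-$. The normaliser of $E$ contains an element $x$ of order $5$ (see [At]), which acts irreducibly on $E/Z(E)$. So $y\mapsto[x,y]$ induces a bijection of $E/Z(E)$. Since $g\in E$ is conjugate to $-g$, we may assume that $g=[x,y]$ with $y\in E$.

The group $\langle x,y\rangle$ contains $E$, which is absolutely irreducible on $V$. Hence it fixes no non-zero vector of $\mathfrak g^*\cong\mathfrak g$. This means that the commutator map is smooth at $(x,y)$; the computation in [AGKS, Proposition 3.1] is valid for any $G$. So every lift of $g$ to $G(R)$ is a commutator.

**4.4. Proof of Theorem B.** The reduction maps of $G$ and $L$ are surjective. By §3.3, an element $x$ as in Proposition 4.1 exists. Now combine that proposition with Lemma 4.2 and §4.3. ∎

## 5. Elements with central reduction

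From now on we assume $(*)$. Then $\mathfrak g$ is an irreducible module for the algebraic group [Hi]. Its highest weight is $p$-restricted, so it is also irreducible for $G(k)$ [St2]. Being self-dual, it carries a non-degenerate invariant bilinear form $\kappa$. The centre of $G$ is étale, so each central $z\in G(k)$ has a unique central lift to $G(\mathcal O)$, again denoted by $z$.

Let $G_j$ be the $j$-th congruence subgroup of $G(\mathcal O)$. Fixing a uniformiser, we identify $G_j/G_{j+1}$ with $\mathfrak g$ for $j\geq1$. The image in $\mathfrak g$ of an element of $G_j$ is its *leading term*.

**5.1. Data attached to a central element.** Let $z\in G(k)$ be central. A *datum* for $z$ consists of $x,y\in G(k)$, a maximal $k$-torus $T'$ and a Frobenius-stable set $\Sigma$ of long roots of $T'$, subject to the following conditions. Here $e_\gamma\in\mathfrak g\otimes\bar k$ denotes a root vector for $T'$.

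1. We have $[x,y]=z$, and $\Gamma:=\langle x,y\rangle$ has order prime to $p$.
2. The fixed space $\mathfrak s:=\mathfrak g^\Gamma$ lies in $\mathrm{Lie}(T')$.
3. We have $(\gamma,\gamma')\geq0$ for all $\gamma,\gamma'\in\Sigma$.
4. The set $\Sigma$ and the roots vanishing on $\mathfrak s$ span a sublattice of $\mathbb Z\Phi$ of index prime to $p$.
5. Each non-zero $A\in\mathfrak g$ has a $G(k)$-conjugate $A'$ with $\kappa(A',e_\gamma)\neq0$ for all $\gamma\in\Sigma$.

Condition (5) is automatic if $\Sigma$ is a single Frobenius orbit. Indeed, the conjugates of $A$ span $\mathfrak g$, and for $A'\in\mathfrak g$ the numbers $\kappa(A',e_\gamma)$, $\gamma\in\Sigma$, are then all zero or all non-zero.

The first step below is a version, for non-split tori and small fields, of Brown's idea [Br] of moving an element into the complement of a Cartan subalgebra.

**Proposition 5.2.** *If $z$ admits a datum, then every element of $zG_1$ is a commutator.*

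*Proof.* By the Schur–Zassenhaus Theorem, $\Gamma$ lifts isomorphically to $G(\mathcal O)$. The lifts of $x,y$ still have commutator $z$. So we may assume that $g\in zG_m\setminus zG_{m+1}$ for some $m\geq1$. Let $A\neq0$ be the leading term of $z^{-1}g$. We first show that, after conjugating $g$,

$$A\in\mathfrak s^\perp\qquad\text{and}\qquad\mathfrak s^\perp+[\mathfrak g,A]=\mathfrak g.\tag{a}$$

By (5), we may assume that $\kappa(A,e_\gamma)\neq0$ for all $\gamma\in\Sigma$. By (3), a sum of two or more elements of $\Sigma$ is neither zero nor a root. So the root subgroups for $\Sigma$ generate a vector group over $k$, which we identify with $\mathfrak u:=\bigoplus_{\gamma\in\Sigma}\bar ke_\gamma$. The element $\exp(u)$ corresponding to $u\in\mathfrak u$ fixes each $e_\gamma$ with $\gamma\in\Sigma$, and sends $h\in\mathfrak s$ to $h+[u,h]$. Hence

$$\kappa\bigl(\mathrm{Ad}(\exp u)^{-1}A,\,h\bigr)=\kappa(A,h)+\kappa(A,[u,h]).$$

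The linear map $\mathfrak u(k)\to\mathfrak s^*$, $u\mapsto\kappa(A,[u,\cdot\,])$, is surjective. For if $h\in\mathfrak s$ is killed by its image, then $\gamma(h)\kappa(A,e_\gamma)=0$ for all $\gamma\in\Sigma$. By (4) and $(*)$, this forces $h=0$.

So conjugation by a suitable $\exp(u)$ moves $A$ into $\mathfrak s^\perp$. It does not change the numbers $\kappa(A,e_\gamma)$. By the same surjectivity and the invariance of $\kappa$, the space $[\mathfrak u(k),A]$ then maps onto $\mathfrak g/\mathfrak s^\perp$. This proves (a).

We now solve $[x',y']=g'$ by successive approximation. Throughout, $x'\in G_1x$, $y'\in G_1y$, and $g'$ is a $G_1$-conjugate of $g$. There are two kinds of corrections.

First, multiply $x',y'$ on the left by elements of $G_j$ with leading terms $Y_1,Y_2$. This multiplies $[x',y']$ by an element of $G_j$ with leading term

$$(1-\mathrm{Ad}\,y)Y_1+(\mathrm{Ad}\,x-1)Y_2.$$

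These terms fill out $\mathfrak s^\perp$. Second, for $j>m$, conjugate $g'$ by an element of $G_{j-m}$ with leading term $Y_3$. This multiplies $g'$ by an element of $G_j$ with leading term $[Y_3,A]$.

Initially $[x,y]\equiv g$ modulo $G_m$. By (a), a correction of the first kind gives a solution modulo $G_{m+1}$. For $j>m$, again by (a), the two kinds together turn a solution modulo $G_j$ into one modulo $G_{j+1}$. The process converges because $\mathcal O$ is complete. ∎

By Theorem B and Proposition 5.2, Theorem A follows once each central element of $G(k)$ is shown to admit a datum. This is done in the next two sections.

## 6. The trivial central element

For $z=1$ we take $T'=T_w$ for a suitable $w$, and $x,y\in T_w(k)$ such that no root is trivial on both. Then (1) and (2) hold.

**6.1. Types $A_r$, $C_r$, $G_2$, $E_7$, and $E_8$ for $p\neq3$.** Take $\alpha$ from the table in §3.3, and $w$ and a regular $x$ as found there. Put $y=1$, and let $\Sigma$ be the $w$-orbit of the highest root. Its elements have the maximal possible coefficient $m$ at $\alpha$. So no sum of two of them is a root or zero, which gives (3).

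In type $C_r$ we have $\Sigma=\{2\varepsilon_i\}$, and the index in (4) is a power of $2$. In the other types (of rank at least $2$), the highest root projects to the fundamental weight at an end of $J$. As in §3.3, the differences of elements of $\Sigma$ then span $\mathbb ZJ$. So the index is $m$, which is $1,3,2,3$ in types $A_r,G_2,E_7,E_8$, respectively. In all cases the index is prime to $p$.

**6.2. Type $E_6$.** Remove $\alpha_1$ from $\Delta$, and use coordinates $e_1,\dots,e_5$ for the remaining system of type $D_5$. Let $w\in W(D_5)$ be given by

$$e_1\mapsto e_2\mapsto e_3\mapsto e_4\mapsto-e_1,\qquad e_5\mapsto-e_5.$$

There is a root $\gamma$ with coefficient $1$ at $\alpha_1$ and projection $\frac12(e_1+e_2+e_3+e_4\pm e_5)$. Let $\Sigma$ be its $w$-orbit. Then (3) holds as in §6.1.

The translates of $w\gamma-\gamma=-e_1\mp e_5$ span the root lattice of $D_5$, so $\Sigma$ spans $\mathbb Z\Phi$. The fixed space of $w$ is spanned by the first fundamental weight and contains no root. Hence Lemma 3.2 provides a regular $x\in T_w(k)$, and we put $y=1$.

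**6.3. Types $B_r$, $D_r$, $F_4$, and $E_8$ for $p=3$.** Here $p$ is odd. The long roots include all $\pm\varepsilon_i\pm\varepsilon_j$, and these span a sublattice of $\mathbb Z\Phi$ of $2$-power index. Let $w$ permute $\varepsilon_1,\dots,\varepsilon_{r-1}$ cyclically and fix $\varepsilon_r$.

By Lemma 3.2(a), no root is trivial on $T_w(k)$. Lemma 3.2(b) applies with $d=2$, using the following generators:

- $\varepsilon_1$ and $\varepsilon_r$ in types $B_r$, $D_r$;
- $\varepsilon_1$ and $\frac12\sum\varepsilon_i$ in type $F_4$;
- $\varepsilon_1+\varepsilon_2$ and $\frac12\sum\varepsilon_i$ in type $E_8$.

This gives $x$ and $y$. Put $\Sigma:=\{\varepsilon_r\pm\varepsilon_i\mid i<r\}$. Then (3) and (4) hold. As $\Sigma$ consists of two Frobenius orbits, (5) needs a proof.

The $e_\gamma$, $\gamma\in\Sigma$, span the natural module for the subgroup of type $D_{r-1}$ with roots $\pm\varepsilon_i\pm\varepsilon_j$ ($i<j<r$). The two orbits span complementary totally singular subspaces $V_+,V_-$, both defined over $k$. By irreducibility, we may assume that the linear form $\kappa(A,\cdot)$ is non-zero on $V_+$.

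Suppose that it vanishes on $V_-$. The subgroup contains an element which fixes $V_+$ pointwise and sends $v\in V_-$ to $v+\phi(v)$, for any alternating $k$-linear map $\phi\colon V_-\to V_+$. Since $\dim V_\pm\geq2$, we can choose $\phi$ with $\kappa(A,\phi(V_-))\neq0$. The resulting conjugate of $A$ is as required.

## 7. Non-trivial central elements

**7.1. The general construction.** Let $z\neq1$. Suppose that $x\in G(k)$ is regular semisimple and conjugate to $z^{-1}x$ over $\bar k$. By Lang's Theorem there is $y\in G(k)$ with $[x,y]=z$. It normalises the torus $C_G(x)$, and its image modulo this torus has the same order as $z$. So (1) holds.

Except in type $C_r$, we find $x$ in a Levi subgroup $L$ as in §3.1, for a new choice of $\alpha$; in type $A$ we take $L=G$. The element $z$ will lie in $\prod\mathrm{SL}_{n_K}$, as in the study of almost commuting pairs in [BFM]. Let $o_K$ be the order of the scalar $z_K$, and write $n_K=o_Kd_K$.

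Let $e\neq0$ have degree $d_K$ over $k$, with minimal polynomial $f$. We write "$x_K^{o_K}=e$" to mean that $x_K$ has characteristic polynomial $f(t^{o_K})$. Then $\det x_K$ is the norm of $(-1)^{o_K-1}e$. If all $x_K$ have this form, then $\chi_L(z^{-1}x)=\chi_L(x)$, so we may take $y\in L(k)$.

In this situation $\mathfrak s\subseteq\mathrm{Lie}(L)$. The $K$-component of an element of $\mathfrak s$ lies in $k[x_K]$ and is invariant under $x_K\mapsto z_Kx_K$. So it lies in the field $E_K:=k[x_K^{o_K}]$.

Let $T'\subseteq L$ be the maximal torus which is diagonal with respect to an $E_K$-basis of each $k^{n_K}$. Then (2) holds. The weights of $T'$ on $k^{n_K}$ are written $\varepsilon_{a,b}$, with $a\in\mathbb Z/d_K$ and $1\leq b\leq o_K$, where the Frobenius map sends $a$ to $a+1$. Let $\Phi_0$ be the set of all roots $\varepsilon_{a,b}-\varepsilon_{a,b'}$, for all $K$. These vanish on $\mathfrak s$.

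In each case below, $\Sigma$ is a single Frobenius orbit, so (5) holds. We only have to check that $x$ is regular and verify (3) and (4).

**7.2. Type $A_{n-1}$.** Write $n=od$, where $o\geq2$ is the order of $z$. Let $e$ generate the group of elements of norm $1$ in $\mathbb F_{q^d}$; it has degree $d$ over $k$. Take $x^o=(-1)^{o-1}e$. Then $\det x=1$, and $x$ has distinct eigenvalues. The roots in $\Sigma:=\{\varepsilon_{a,1}-\varepsilon_{a+1,2}\}$ are mutually orthogonal, and $\Sigma\cup\Phi_0$ spans $\mathbb Z\Phi$.

**7.3. Types $B_r$ and $D_r$, with $z$ trivial on the natural module.** Put $d=r-1$ in type $B_r$ and $d=r-2$ in type $D_r$, and take $\alpha=\alpha_d$. The factors of $L$ are $\mathrm{SL}_d$ and one or two copies of $\mathrm{SL}_2$. The element $z$ is $1$ in the first factor and $-1$ in the others.

The determinant of the first component is $\varpi$, so it may be arbitrary. Let that component of $x$ be a generator $e$ of $\mathbb F_{q^d}^\times$. Let the other components have trace $0$ and the required determinant.

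The values $\varepsilon_i(x)$ are the conjugates $e^{q^a}$ for $i\leq d$, and are $\pm1$ for $i>d$. The $2d$ elements $e^{\pm q^a}$ are distinct, since $q^d-1>q^{d-1}+1$. The roots of the factors $\mathrm{SL}_2$ take the value $-1$. So $x$ is regular.

Take $\Sigma:=\{\varepsilon_i+\varepsilon_r\mid i\leq d\}$. Then (3) holds, and $\Sigma\cup\Phi_0$ spans $\mathbb Z\Phi$. By triality, this settles type $D_4$ completely.

**7.4. Type $D_r$, the remaining elements.** Let first $r=2d\geq6$. Up to a graph automorphism, $z=-1\in\mathrm{SL}_r$ for $\alpha=\alpha_r$, and $L$ is given by $\det l=t^2$. Let $e$ generate $\mathbb F_{q^d}^\times$. We take a matrix $x_1$ with $x_1^2=-e^2$. Its determinant is a square, so it defines an element $x\in L(k)$. The $2d$ elements $e^{\pm2q^a}$ are distinct, because $q^d-1>2(q^{d-1}+1)$. So $x$ is regular.

Now let $r=2d+3$, so that $z$ has order $4$ and $q\equiv1\bmod4$. For $\alpha=\alpha_{2d}$, the factors are $\mathrm{SL}_{2d}$ and $\mathrm{SL}_4$, and $z=(-1,\zeta)$ with $\zeta$ of order $4$. Take $x=(x_1,x_2)$, where $x_1^2=e$ generates $\mathbb F_{q^d}^\times$, and $x_2^4$ is the scalar which gives the required determinant.

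The eigenvalues of $x_2$ differ by fourth roots of unity, which implies $\varepsilon_i(x)^2=\pm1$ for $i>2d$. The $2d$ elements $e^{\pm q^a}$ are distinct, and so differ from $\pm1$. So $x$ is regular.

In both cases take $\Sigma:=\{\varepsilon_{a,1}+\varepsilon_{a,2}\}$, using the weights of the first factor. These roots are mutually orthogonal, and $\Sigma\cup\Phi_0$ spans a sublattice of $2$-power index.

**7.5. Type $C_r$.** Here $z=-1$, and $r=2d$ or $r=2d+1$. Let $e\in\mathbb F_{q^{2d}}$ have order $2(q^d+1)$, so that $e^{q^d}=-e^{-1}$.

The $4d$ elements $e^{\pm q^a}$ ($0\leq a<2d$) are distinct. Indeed, a relation $e^{q^a\pm1}=1$ with $0\leq a\leq d$ and non-zero exponent is impossible, since the exponent is too small. For $a=d+b$ with $0<b<d$, it would make $q^d+1$ divide $q^b\pm1$, which is also impossible.

Let $x$ be $e\in\mathrm{GL}_{2d}(k)\subseteq\mathrm{Sp}_{4d}(k)$, extended by an element of order $4$ in $\mathrm{SL}_2(k)$ if $r$ is odd. Then $x$ is regular and has the same eigenvalues as $-x$. Take $T'=C_G(x)$ and $\Sigma:=\{2\varepsilon_i\mid i\leq2d\}$.

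If $r$ is odd, then $y$ interchanges the two eigenlines of the last block, so $2\varepsilon_r$ vanishes on $\mathfrak s$. Hence (2) and (3) hold, and the index in (4) is a power of $2$.

**7.6. Type $E_6$.** Here $q\equiv1\bmod3$. For $\alpha=\alpha_2$ we have $L=\{(l,t)\in\mathrm{GL}_6\times\mathbb G_m\mid\det l=t^3\}$, and $z$ is a scalar of order $3$ in $\mathrm{SL}_6$. The positive layers are $\Lambda^3l\otimes t^{-1}$ and $t$.

Let $\zeta\in k^\times$ have order $3$, and let $e\in\mathbb F_{q^2}$ have order $q+1\geq5$. Take $x=(x_1,\zeta)$ with $x_1^3=e$. The eigenvalues of $x$ on the first layer have cubes $e^{\pm1}$ or $e^{\pm3}$, which differ from $1$. So $x$ is regular.

Let $\Sigma$ consist of the two roots $\varepsilon_{a,1}+\varepsilon_{a,2}+\varepsilon_{a+1,1}-\varpi$, for $a\in\mathbb Z/2$. Their difference is the root $\varepsilon_{0,2}-\varepsilon_{1,2}$, which gives (3). Together with $\Phi_0$, this difference spans $\mathbb ZJ$. Since $\Sigma$ lies in the first layer, $\Sigma\cup\Phi_0$ spans $\mathbb Z\Phi$.

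**7.7. Type $E_7$.** For $\alpha=\alpha_3$ the factors are $\mathrm{SL}_2$ and $\mathrm{SL}_6$, and $z=(1,-1)$. As modules for $\mathrm{SL}_2\times\mathrm{SL}_6$, the positive layers are $V_2\otimes\Lambda^2V_6$, $\Lambda^4V_6$ and $V_2$.

Let $x_1\in\mathrm{SL}_2(k)$ be semisimple of order $q+1$. Let $e\in\mathbb F_{q^3}$ have order $q^2+q+1$, and take $x_2\in\mathrm{SL}_6(k)$ with $x_2^2=-e^2$. The eigenvalues of $x_2$ on $\Lambda^2V_6$ have the form $\pm e^{2q^a}$ or $\pm e^{-q^a}$. None of them lies in $\mathbb F_{q^2}$. Hence $x=(x_1,x_2)$ has no eigenvalue $1$ on the positive layers, and it is regular.

Let $\Sigma$ consist of the six roots in the first layer with weights $\nu+\varepsilon_{a,1}+\varepsilon_{a+1,1}$, where $\nu$ is a weight of $V_2$ and $a\in\mathbb Z/3$. Two distinct ones differ by a root or by a sum of two orthogonal roots, which gives (3). These differences and $\Phi_0$ span $\mathbb ZJ$, so $\Sigma\cup\Phi_0$ spans $\mathbb Z\Phi$.

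The groups of types $G_2$, $F_4$, $E_8$ have trivial centre. So the proof of Theorem A is complete. ∎

**Example 7.8.** Let $r\geq3$ be odd. The group $\mathrm{Sp}_{2r}(\mathbb F_2)$ is simple, but *$-1$ is not a commutator in $\mathrm{Sp}_{2r}(\mathbb Z_2)$.* (For the analogous phenomenon in $\mathrm{SL}_2$, see Thompson [Th].)

Indeed, suppose that $xy=-yx$ in $\mathrm{Sp}_{2r}(\mathbb Q_2)$. The semisimple parts satisfy the same relation, so we may assume that $x,y$ are semisimple. Let $V_{a,b}$ be the common eigenspace of $x^2,y^2$ over $\overline{\mathbb Q}_2$ with eigenvalues $a,b$. It is stable under $x,y$, and taking determinants shows that its dimension is even. It is dual to $V_{a^{-1},b^{-1}}$. So the spaces with $(a,b)\notin\{\pm1\}^2$ contribute a multiple of $4$ to $2r$.

The other spaces are non-degenerate and defined over $\mathbb Q_2$. If $a=1$, then $y$ interchanges the two eigenspaces of $x$, which are non-degenerate; the case $b=1$ is symmetric. If $a=b=-1$, we have a module over Hamilton's quaternions, which form a division algebra over $\mathbb Q_2$. In each case the dimension is divisible by $4$. Hence $r$ is even, a contradiction.
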